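\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lip}{\mathrm{Lip}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title{Euclidean distortion and Gaussian cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, self-contained proof that $n$-point metrics of negative
type have Euclidean distortion $O(\sqrt{\log n})$. This is the embedding
theorem of Arora, Lee and Naor, in the sharp form due to Chang, Naor and
Ren. The embedding is given by one explicit formula, and its analysis uses
Jensen's inequality, an integration by parts in one variable, and a
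telescoping sum. The Arora--Rao--Vazirani structure theorem and its chaining
argument are not needed. The same formula rounds the semidefinite
relaxation of the Sparsest Cut problem with general demands.
\end{abstract}

\section{Introduction}

By a theorem of Bourgain~\cite{Bourgain}, any $n$-point metric space can be
represented in Hilbert space with distortion $O(\log n)$. For general
metrics this cannot be improved~\cite{LLR,AR}. There has long been interest
in doing better for subsets of $L_1$, and for the larger class of metrics
that arise as solutions of the Goemans--Linial relaxation of the Sparsest
Cut problem~\cite{Goemans}.

These are the metrics of {\em negative type}: the finite metric spaces
$(X,d)$ for which there are Euclidean vectors $\{v_x\}_{x\in X}$ with
$d(x,y)=\|v_x-v_y\|_2^2$. The {\em Euclidean distortion} $c_2(X)$ is the
infimum of $\|\varphi\|_{\Lip}\|\varphi^{-1}\|_{\Lip}$ over injections
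$\varphi$ of $X$ into a Hilbert space. Enflo~\cite{Enflo} showed that the
Hamming cube with $n$ points, which has negative type, has Euclidean
distortion $\sqrt{\log_2 n}$. Arora, Lee and Naor~\cite{ALN} proved the
nearly matching bound $c_2(X)=O(\sqrt{\log n}\cdot\log\log n)$ for all
$n$-point spaces of negative type, and Chang, Naor and Ren~\cite{CNR}
removed the factor $\log\log n$.

Both proofs are assembled from several substantial results. The purpose of
this paper is to give a direct proof, about two pages long, of the sharp
bound, and hence also of the main theorem of~\cite{ALN}.

\begin{theorem}\label{thm:main}
If $(X,d)$ is a metric space of negative type with $n\ge 2$ points, then
$$
c_2(X)=O\left(\sqrt{\log n}\right).
$$
\end{theorem}

\medskip\noindent{\bf Related work.}
The earlier proofs start from the structure theorem of Arora, Rao and
Vazirani~\cite{ARV}, in the stronger form found by Lee~\cite{Lee}. That
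theorem is proved by chaining random matchings with the help of
concentration of measure. Rothvoss~\cite{Rothvoss} streamlined the chaining
by tracking expected maxima of Gaussian projections over neighborhoods.
Chawla, Gupta and R\"acke~\cite{CGR} used reweighting to obtain a guarantee
for each pair of points, and reached distortion $O((\log n)^{3/4})$ through
the measured descent method of Krauthgamer, Lee, Mendel and
Naor~\cite{KLMN}. The proof in~\cite{ALN} adds random sampling, localization
by padded partitions, and a gluing theorem that is applied $O(\log\log n)$
times. The proof in~\cite{CNR} refines the chaining argument to construct
random zero sets whose quality depends on the local growth of balls, and
then applies measured descent. Our argument uses no chaining, concentration
of measure, reweighting, random partitions or gluing theorem.

It does borrow several ideas. The principle that each scale should cost the
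square root of the logarithm of a local growth ratio is pursued
in~\cite{ALN} and realized in~\cite{CNR}, which is the closest earlier work.
The telescoping of these ratios comes from~\cite{FRT,KLMN}. Schoenberg's
kernel~\cite{Schoenberg} serves to isolate a scale in~\cite{MN,Lee,ALN}. A
maximum of cones is McShane's extension formula~\cite{McShane}. That formula
is applied to each sample of a Gaussian process in Mendel's
proof~\cite{Mendel} of the Johnson--Lindenstrauss extension theorem, a
method that goes back to Marcus and Pisier~\cite{MP}, and randomly shifted
distance functions are used for clustering in~\cite{MPX}. Controlling the
ball averages of a process by Jensen's inequality is a standard device in
the study of sample continuity; see~\cite{GRR}. What appears to be new is
the embedding itself, and the observation that integrating a maximum of
cones by parts can replace the chaining argument.

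\subsection{Algorithmic application: rounding for Sparsest Cut}
\label{section:algorithmic}

Let $V$ be a finite set, and assign to each unordered pair of its elements a
capacity $C(u,v)\ge0$ and a demand $D(u,v)\ge0$, the demands not all being
zero. For $S\subseteq V$, let $\mathrm{cap}(S)$ and $\mathrm{dem}(S)$ be the
total capacity and total demand of the pairs that $S$ separates. The
Sparsest Cut problem asks for the minimum $\Phi^*$ of
$\Phi(S)=\mathrm{cap}(S)/\mathrm{dem}(S)$ over sets with
$\mathrm{dem}(S)>0$. Call a vertex a {\em terminal} if it belongs to a pair
of positive demand. Our embedding gives a simple rounding procedure that
attains the approximation ratio of~\cite{CNR}.

\begin{theorem}\label{thm:algorithm}
For instances with $k$ terminals, a set $S$ with
$\Phi(S)=O(\sqrt{\log k})\,\Phi^*$ can be found in randomized polynomial
time.
\end{theorem}

\medskip\noindent{\bf Structure of the paper:}
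Section~\ref{section:overview} motivates the construction.
Sections~\ref{section:single} and~\ref{section:proof} contain the whole
proof of Theorem~\ref{thm:main}. Section~\ref{section:sparsest} derives
Theorem~\ref{thm:algorithm}, and Section~\ref{section:conclude} comments on
the scope of the method.

\section{Overview of the proof of Theorem~\ref{thm:main}}
\label{section:overview}

\noindent{\bf Remarks on notation.}
Logarithms are natural unless a base is shown, $t_+=\max\{t,0\}$, and
$B(x,s)=\{z\in X: d(x,z)\le s\}$. A random function $f:X\to\R$ is viewed as
a map into $L_2$, so that $\|f(x)-f(y)\|_2^2=\E|f(x)-f(y)|^2$.

\medskip
Fix a scale $r$, and take standard Gaussian variables $\{G_w\}_{w\in X}$
with correlations $e^{-d(w,w')/r}$. Over each point $w$ place a cone of
height $rG_w$ and slope $a$, and form the upper envelope
$$
f(x)=\max_{w\in X}\big(rG_w-a\,d(x,w)\big)_+ .
$$
Every sample of $f$ is $a$-Lipschitz. If $a$ is a large multiple of
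$\sqrt{\log n}$, then typically all the $G_w$ are below $a$, so each cone
vanishes beyond distance $r$ from its center.

Let $d(x,y)$ be a large constant multiple of $r$. Increase $G_x$ at unit
speed, moving the other variables according to their correlations with it.
The cones centered near $x$ rise at a rate comparable to $r$, and those
centered near $y$ rise much more slowly. So whenever $f(x)>0$, the
difference $f(x)-f(y)$ grows at a rate comparable to $r$, {\em whichever
cones attain the two maxima}. By Gaussian integration by parts, the expected
rate equals $\E[G_x(f(x)-f(y))]$, which is at most $\|f(x)-f(y)\|_2$. Thus
an $O(\sqrt{\log n})$-Lipschitz map separates such pairs by $\Omega(r)$.
This is the kind of conclusion for which earlier proofs rely on~\cite{ARV}.

To handle all scales at no extra cost, we give each cone its own slope
$a_w$, with $a_w^2$ proportional to the logarithm of a growth ratio of balls
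around $w$ at scale $r$. These logarithms add up to $O(\log n)$ over the
dyadic scales. Such slopes may be too small to dominate all the nearby
variables $G_w$. However, by Jensen's inequality they do typically dominate
the {\em averages} of $G$ over balls, near at least one of $x$ and $y$. The
averages respond to $G_x$ much as the individual variables do, so we use
them as heights. Finally, we cap the heights so that no cone ever reaches
beyond distance $r$.

\section{Single scale embeddings}\label{section:single}

Throughout this section $(X,d)$ is a finite metric space of negative type
and $r>0$ is fixed. We use two classical facts.

\begin{fact}[Schoenberg~\cite{Schoenberg}]\label{fact:kernel}
There is a centered Gaussian vector $(G_z)_{z\in X}$ with
$\E[G_zG_{z'}]=e^{-d(z,z')/r}$ for all $z,z'\in X$.
\end{fact}

\begin{proof}
Write $d(z,z')=\|v_z-v_{z'}\|_2^2$ and put
$\theta_z=\sqrt{2/r}\,\langle g,v_z\rangle$, where $g$ is a standard
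Gaussian vector. Then
$e^{-d(z,z')/r}=\E\cos(\theta_z-\theta_{z'})
=\E[\cos\theta_z\cos\theta_{z'}+\sin\theta_z\sin\theta_{z'}]$,
so this matrix is positive semidefinite.
\end{proof}

\begin{fact}[Gaussian integration by parts]\label{fact:parts}
If $\xi$ is a standard Gaussian variable and $\psi:\R\to\R$ is continuous
and piecewise polynomial with finitely many pieces, then
$\E[\xi\psi(\xi)]=\E\,\psi'(\xi)$.
\end{fact}

\begin{proof}
Integrate by parts, using $te^{-t^2/2}=-(e^{-t^2/2})'$.
\end{proof}

\begin{definition}[Gaussian cones]\label{def:cones}
With $G$ as in Fact~\ref{fact:kernel}, set for each $w\in X$
$$
H_w=\frac{1}{|B(w,2r)|}\sum_{z\in B(w,2r)}G_z,
\qquad
\rho_w=\frac{|B(w,20r)|}{|B(w,2r)|},
\qquad
a_w=4\sqrt{\log\rho_w},
$$
and define the bounded random function
\begin{equation}\label{eq:def}
f_r(x)=\max_{w\in X}\Big(r\min\{H_w,a_w\}-a_w\,d(x,w)\Big)_+ .
\end{equation}
\end{definition}

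The expression in parentheses is at most $a_w(r-d(x,w))$. Hence
\begin{equation}\label{eq:local}
\text{only points $w\in B(x,r)$ can give a nonzero term in \eqref{eq:def}.}
\end{equation}

\subsection{The upper bound}

We measure the growth of $X$ around $x$ by
$$
\gamma_r(x)=\log\frac{|B(x,32r)|}{|B(x,r)|}.
$$

\begin{lemma}[Local slopes]\label{lem:upper}
For all $x,y\in X$ and every value of $G$,
$$
|f_r(x)-f_r(y)|^2\le 16\big(\gamma_r(x)+\gamma_r(y)\big)\,d(x,y)^2 .
$$
\end{lemma}

\begin{proof}
We may assume that $f_r(x)>f_r(y)$, so that $f_r(x)>0$. Let $w$ attain the
maximum defining $f_r(x)$. Using the same $w$ to bound $f_r(y)$ from below,
$$
f_r(x)-f_r(y)\le a_w\big(d(y,w)-d(x,w)\big)\le a_w\,d(x,y).
$$
By~\eqref{eq:local} we have $d(x,w)\le r$. Thus $B(w,2r)\supseteq B(x,r)$
and $B(w,20r)\subseteq B(x,32r)$, which gives $a_w^2\le16\gamma_r(x)$.
\end{proof}

\subsection{The lower bound}

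We first show that near one point of a well separated pair, the caps
in~\eqref{eq:def} are rarely reached.

\begin{lemma}[Ball averages]\label{lem:averages}
Suppose that $8r\le d(x,y)\le16r$ and $|B(x,3r)|\le|B(y,3r)|$. Then with
probability at least $9/10$ we have $H_w<a_w$ simultaneously for all
$w\in B(x,r)$.
\end{lemma}

\begin{proof}
Let $U=B(x,3r)$ and $M=\frac1{|U|}\sum_{z\in U}e^{G_z^2/4}$. Each $G_z$ is
standard Gaussian, so $\E M=\sqrt2$. By Markov's inequality, $M<16$ with
probability at least $1-\sqrt2/16>9/10$.

Assume that $M<16$, and let $w\in B(x,r)$. The ball $B(w,2r)$ lies inside
$U$, while $B(w,20r)$ contains the two disjoint balls $U$ and $B(y,3r)$.
Therefore
$$
\rho_w\ge\frac{2|U|}{|B(w,2r)|}\ge2 .
$$
Jensen's inequality for the convex function $t\mapsto e^{t^2/4}$ now gives
$$
e^{H_w^2/4}\le\frac1{|B(w,2r)|}\sum_{z\in B(w,2r)}e^{G_z^2/4}
\le\frac{|U|\,M}{|B(w,2r)|}<8\rho_w\le\rho_w^4=e^{a_w^2/4},
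$$
and so $H_w<a_w$.
\end{proof}

\begin{lemma}[Separation]\label{lem:lower}
Under the hypotheses of Lemma~\ref{lem:averages},
$$
\|f_r(x)-f_r(y)\|_2\ \ge\ \E\big[G_x\big(f_r(x)-f_r(y)\big)\big]\ \ge\
\frac r{80}.
$$
\end{lemma}

\begin{proof}
The first inequality is Cauchy--Schwarz. For the second, let $\xi=G_x$ and
$$
c_w=\E[\xi H_w]=\frac1{|B(w,2r)|}\sum_{z\in B(w,2r)}e^{-d(x,z)/r}\in(0,1].
$$
By the triangle inequality,
\begin{equation}\label{eq:correlations}
c_w\ge e^{-3}\quad\text{for }w\in B(x,r),
\qquad\qquad
c_w\le e^{-5}\quad\text{for }w\in B(y,r).
\end{equation}
Write $H_w=c_w\xi+R_w$. The vector $R=(R_w)_{w\in X}$ is jointly Gaussian
with $\xi$ and uncorrelated with it, hence independent of it. For fixed $R$,
both $f_r(x)$ and $f_r(y)$ are continuous, nondecreasing, piecewise affine
functions of $\xi$ with finitely many pieces. Let $\partial$ denote the
derivative in $\xi$, which exists outside a finite set. Applying
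Fact~\ref{fact:parts} conditionally on $R$ gives
\begin{equation}\label{eq:parts}
\E\big[\xi\big(f_r(x)-f_r(y)\big)\big]
=\E\,\partial f_r(x)-\E\,\partial f_r(y).
\end{equation}

By~\eqref{eq:local}, each affine piece of $f_r(y)$ has slope $0$ or $rc_w$
for some $w\in B(y,r)$. So~\eqref{eq:correlations} gives
$\partial f_r(y)\le re^{-5}$ almost surely.

Next, let $\mathcal E$ be the event that $H_x>0$ and that $H_w<a_w$ for all
$w\in B(x,r)$. The centered Gaussian variable $H_x$ is nondegenerate because
$c_x>0$. Hence Lemma~\ref{lem:averages} gives
$\Pr[\mathcal E]\ge\frac12-\frac1{10}=\frac25$. On $\mathcal E$ the term
$w=x$ in~\eqref{eq:def} is positive and no cap with $w\in B(x,r)$ is
reached, so by~\eqref{eq:local},
$$
f_r(x)=\max_{w\in B(x,r)}\big(rc_w\,\xi+rR_w-a_w\,d(x,w)\big).
$$
For fixed $R$, the event $\mathcal E$ is an open set of values of $\xi$, so
we may differentiate this identity on it. By~\eqref{eq:correlations},
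$\partial f_r(x)\ge re^{-3}$ almost surely on $\mathcal E$. Elsewhere
$\partial f_r(x)\ge0$. The right side of~\eqref{eq:parts} is therefore at
least $r\big(\frac25e^{-3}-e^{-5}\big)>r/80$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{section:proof}

The function $f_r$ vanishes identically unless some $a_w$ is nonzero, which
requires a distance of $X$ to lie in $(2r,20r]$. Hence the map into Hilbert
space
$$
\varphi=\bigoplus_{m\in\Z}f_{2^m}
$$
has only $O(n^2)$ nonzero summands. As $m$ runs over $\Z$, the size of
$B(x,2^m)$ increases from $1$ to $n$, so
\begin{equation}\label{eq:telescope}
\sum_{m\in\Z}\gamma_{2^m}(x)
=\sum_{m\in\Z}\Big(\log|B(x,2^{m+5})|-\log|B(x,2^m)|\Big)=5\log n .
\end{equation}
Summing Lemma~\ref{lem:upper} over the scales yields
$\|\varphi(x)-\varphi(y)\|_2^2\le160\,(\log n)\,d(x,y)^2$.

Given distinct $x,y\in X$, choose $r=2^m$ with $8r\le d(x,y)\le16r$.
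Exchanging $x$ and $y$ if necessary, we have $|B(x,3r)|\le|B(y,3r)|$, and
Lemma~\ref{lem:lower} gives
$$
\|\varphi(x)-\varphi(y)\|_2\ge\|f_r(x)-f_r(y)\|_2\ge\frac r{80}
\ge\frac{d(x,y)}{1280}.
$$
Thus $c_2(X)\le1280\sqrt{160\log n}$. \qed

\section{The sparsest cut problem with general demands}
\label{section:sparsest}

We now prove Theorem~\ref{thm:algorithm}. The passage from an embedding to a
cut is the usual one~\cite{LLR,AR}. Since our embedding can be sampled
directly, we do not need a second semidefinite program to find it.

\subsection{A random map into the line}

Let $(Y,d)$ be a finite metric space, and let $X\subseteq Y$ be a subset of
negative type with $2\le|X|\le k$. Build $H_w$ and $a_w$ from $X$ alone.
Formula~\eqref{eq:def} then defines $f_r$ on all of $Y$. Take independent
uniform signs $\varepsilon_m$, independent of the functions $f_{2^m}$, and
put
$$
F=\sum_{m\in\Z}\varepsilon_mf_{2^m},\qquad L=\sqrt{160\log k}.
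$$
The sum has $O(k^2)$ nonzero terms, so $F$ can be sampled in polynomial
time.

\begin{lemma}\label{lem:line}
For all $u,v\in Y$ we have $\|F(u)-F(v)\|_2\le L\,d(u,v)$. For all
$x,y\in X$ we have $\E|F(x)-F(y)|\ge c\,d(x,y)$, where $c>0$ is a universal
constant.
\end{lemma}

\begin{proof}
For $u\in Y$, keep the notation $B(u,s)=\{z\in X:d(u,z)\le s\}$, and define
$\gamma_r(u)$ with $\max\{1,|B(u,s)|\}$ in place of $|B(u,s)|$. If
$f_r(u)>0$ then $B(u,r)$ is nonempty by~\eqref{eq:local}, so the proof of
Lemma~\ref{lem:upper} applies on $Y$. The sum in~\eqref{eq:telescope} is now
$5\log|X|$. As the signs are orthonormal, the first assertion follows.

For distinct $x,y\in X$, choose $r$ and order the pair as in
Section~\ref{section:proof}, and let $h=f_r(x)-f_r(y)$. Averaging over the
signs of the other scales shows that $\E|F(x)-F(y)|\ge\E|h|$. In the
notation of the proof of Lemma~\ref{lem:lower}, both $\partial f_r(x)$ and
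$\partial f_r(y)$ lie in $[0,r]$, so $|\partial h|\le r$.
Fact~\ref{fact:parts}, applied conditionally on $R$ to $\xi|h|$, gives
$\E[\xi^2|h|]\le\E|h|+r$. By Lemma~\ref{lem:lower} and Cauchy--Schwarz,
$$
(r/80)^2\le\big(\E[\xi h]\big)^2\le\E|h|\cdot\E[\xi^2|h|]
\le\E|h|\cdot\big(\E|h|+r\big).
$$
Hence $\E|h|\ge r/12800$, and $r\ge d(x,y)/16$.
\end{proof}

\subsection{The Sparsest Cut}

We may assume that $\Phi^*>0$, since otherwise some connected component of
the graph of positive capacities is an optimal cut. The Goemans--Linial
semidefinite program minimizes $\sum C(u,v)\,d(u,v)$ over all
$d(u,v)=\|p_u-p_v\|_2^2$ that satisfy the triangle inequality and
$\sum D(u,v)\,d(u,v)=1$. A rescaled optimal cut is feasible, so the value of
the program is at most $\Phi^*$. As is customary, we disregard questions of
numerical precision.

\medskip\noindent{\bf The algorithm.}
\begin{enumerate}
\setlength{\itemsep}{0pt}
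\item Solve the semidefinite program. Let $Y$ be the metric space obtained
from $(V,d)$ by identifying points at distance zero, and let $X$ be the
image of the terminals.
\item Sample $F$, and regard it as a function on $V$.
\item Among the sets $S_t=\{v\in V:F(v)\le t\}$ of positive demand, if there
are any, output the sparsest.
\end{enumerate}

\begin{claim}\label{claim:round}
With probability at least $c^2/(4L^2)$, the algorithm outputs a set $S$ with
$\Phi(S)\le 2L\Phi^*/c$.
\end{claim}

\begin{proof}
Let $N=\sum C(u,v)|F(u)-F(v)|$ and $Q=\sum D(u,v)|F(u)-F(v)|$.
Lemma~\ref{lem:line} gives $\E N\le L\Phi^*$ and $\E Q\ge c$, and together
with the triangle inequality in $L_2$ it gives $\|Q\|_2\le L$. Set
$$
Z=Q-\frac{c}{2L\Phi^*}N
=\int_{\R}\Big(\mathrm{dem}(S_t)-\frac{c}{2L\Phi^*}\,\mathrm{cap}(S_t)\Big)dt .
$$
Then $c/2\le\E Z\le\E[Q\,\mathbf 1_{Z>0}]\le L\sqrt{\Pr[Z>0]}$. When $Z>0$
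the integrand is positive for some $t$. For that $t$ we have
$\mathrm{dem}(S_t)>0$ and $\Phi(S_t)<2L\Phi^*/c$.
\end{proof}

Repeating steps 2 and 3 independently $O(\log k)$ times and keeping the best
cut raises the success probability to $1/2$. This proves
Theorem~\ref{thm:algorithm}.

\section{Concluding remarks}\label{section:conclude}

\begin{itemize}
\item The order $\sqrt{\log n}$ in Theorem~\ref{thm:main} is optimal
by~\cite{Enflo}. By the work of Naor and Young~\cite{NY}, it remains optimal
for metrics of negative type when the target is $L_1$. We have not tried to
optimize the constants.

\item Negative type enters only through Fact~\ref{fact:kernel}. What the
proof needs at each scale $r$ is a positive semidefinite matrix indexed by
$X$, with unit diagonal and nonnegative entries, which are at least $e^{-3}$
at distances up to $3r$ and at most $e^{-5}$ at distances from $5r$ on.

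\item The results of~\cite{CNR} go beyond Theorem~\ref{thm:main}. They
provide random zero sets, and they cover all finite spaces that embed
quasisymmetrically into Hilbert space, with constants depending on the
modulus. We have not reproved those statements. It would be interesting to
know whether Gaussian cones lead to short proofs of them as well.
\end{itemize}

\end{document}
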